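\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\Is}{I^{\sharp}}
\newcommand{\KC}{\widetilde{KC}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\q}{\mathrm{q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rank}{\operatorname{rank}}

\title{Khovanov homology detects the unknot in $\#^r(S^2\times S^1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

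\begin{abstract}
We prove that the Khovanov homology of Rozansky and Willis, with $\Z/2$ coefficients, detects the unknot in $M^r=\#^r(S^2\times S^1)$ for every $r$. More generally, this homology is finite-dimensional exactly when the link lies in a ball, and its rate of growth determines the number of $S^2\times S^1$ summands needed to contain the link. The proof compares the infinite full twist with singular instanton homology. It rests on a vanishing theorem in characteristic two: the Bennequin surface of the torus link $T(4,10)$ induces the zero map on instanton homology.
\end{abstract}

\section{Introduction}

In \cite{KMunknot} Kronheimer and Mrowka proved that Khovanov homology \cite{Kho} detects the unknot in $S^3$, by means of a spectral sequence converging to singular instanton homology $\Is$. At about the same time, Rozansky \cite{Roz} defined a Khovanov homology for links in $S^2\times S^1$. Willis \cite{Wil} later extended it to $M^r:=\#^r(S^2\times S^1)$.

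This theory applies to \emph{even} links, meaning those that vanish in $H_1(M^r;\Z/2)$. One replaces each handle of $M^r$ by $k$ full twists to obtain a link $L(k)\subset S^3$, and $Kh(L)$ is the limit of the top homological degrees of $Kh(L(k))$ as $k\to\infty$. It has since become a tool for genus bounds \cite{MMSW} and for skein lasagna modules \cite{RSWWZ}. To our knowledge, however, it was not known to detect the unknot for any $r\geq1$, nor even to be non-zero for every even link.

Our goal is to settle both questions. All links are non-empty. For $L\subset M^r$, let $\rho(L)$ be the least $\rho$ such that $L$ lies in the first summand of some decomposition $M^r\cong M^\rho\#M^{r-\rho}$. Thus $\rho(L)=0$ exactly when $L$ lies in a ball. We write $\kk=\Z/2$.

\begin{theorem}\label{thm:main}
Let $L\subset M^r$ be an even link. For every sufficiently large $e$ there are constants $0<c<C$ such that, for all large $d$,
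\[
c\,d^{\rho(L)}\ \leq \sum_{h\geq -d,\ \ q-2h\leq e}\dim Kh^{h,q}(L;\kk)\ \leq\ C\,d^{\rho(L)}.
\]
In particular, $Kh(L;\kk)$ determines $\rho(L)$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $L\subset M^r$ be an even link.
\begin{enumerate}[(i)]
\item $Kh(L;\kk)$ is non-zero. It is finite-dimensional if and only if $L$ lies in a ball.
\item $L$ is the unknot if and only if $\dim Kh(L;\kk)=2$.
\item Every link that is detected by $Kh(\,\cdot\,;\kk)$ among links in $S^3$ is also detected among even links in $M^r$. Examples are the unlinks \cite{HN,BaSe} and the trefoils \cite{BS}.
\end{enumerate}
\end{corollary}

The closest earlier result is the split link detection theorem of Lipshitz and Sarkar \cite{LS}, which builds on work of Hedden and Ni \cite{HN}. It corresponds roughly to the case of part (i) in which $r=1$ and $L$ meets the belt sphere twice. Detection theorems are also known for the Khovanov homologies of links in the solid torus and in other thickened surfaces \cite{XZ,LXZ}. Those theories come from finite cubes of resolutions, to which the method of \cite{KMunknot} can be adapted.

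In $M^r$ there is a new difficulty. If $2p$ strands pass through a handle, then $Kh(L(k))$ can occupy about $2p^2k$ homological degrees, of which $Kh(L)$ sees only about $2k$. A lower bound for $\Is(L(k))$ therefore says nothing about $Kh(L)$ until we know where in $Kh(L(k))$ the instanton homology comes from. The following theorem lets us locate it.

\begin{theorem}\label{thm:vanishing}
Let $\F_4$ be the full twist on four strands, and let $\beta=(\sigma_1\sigma_2\F_4\sigma_3)^2$, a positive braid with closure $T(4,10)$. The Bennequin surface of $\beta$ induces the zero map $\Is(\emptyset;\kk)\to\Is(T(4,10);\kk)$.
\end{theorem}

The class that vanishes here is dual to Plamenevskaya's transverse invariant \cite{Pla}. A rough outline of the rest of the argument follows.

By Theorem \ref{thm:vanishing}, instanton homology over $\kk$ treats four parallel strands as a summand of a complex of tangles with turnbacks. Turnbacks slide through full twists, so twisting any even number of strands reduces to twisting two. We deduce that $\dim\Is(L(k))$ is bounded by a fixed number of diagonals of $Kh(L(k))$. On those diagonals, the finite twist can be compared with the infinite twist up to an error of $O(k^{r-1})$. On the other hand, a sutured hierarchy shows that $\dim\Is(L(k))\geq ck^r$ when the exterior of $L$ is irreducible.

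The passage from a vanishing map to a summand is borrowed from Seidel's split-generation criterion \cite{Sei}, and the dependence of such statements on the characteristic is familiar for Fukaya categories \cite{EL}. The lower bound is an instanton analogue, in several variables, of results of Ni \cite{Ni} and Hedden--Mark \cite{HM}. Their proofs use twisted coefficients in Heegaard Floer homology; ours does not.

\subsection{Future work}
Our proof uses characteristic two in an essential way, and we do not know whether Theorem \ref{thm:main} holds over $\mathbb{Q}$. We also count only finitely many diagonals. It would be interesting to know whether the growth of all of $Kh(L)$ detects the minimal number of intersections of $L\subset M^1$ with a non-separating sphere.

\subsection{Organization of the paper}
Section \ref{sec:background} fixes notation and states the results that we quote. In Section \ref{sec:vanishing} we prove Theorem \ref{thm:vanishing}. Section \ref{sec:upper} bounds $\Is(L(k))$ from above in terms of $Kh(L)$, and Section \ref{sec:lower} bounds it from below. Section \ref{sec:proof} combines the two bounds.

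\section{Twists and instanton homology}\label{sec:background}
\subsection{Overview, conventions, and notation}

\begin{definition}\label{def:notation}
Coefficients are in $\kk$ unless stated otherwise. We use the following notation.
\begin{itemize}
\item $\KC(Z)$ is Bar-Natan's complex \cite{BN} of a tangle diagram $Z$, without the shifts that depend on orientation. A vertex $v$ of the cube has homological degree $|v|$ and $q$-shift $|v|$. Grading shifts are written $\h^a\q^b$, and we put $\delta:=q-2h$.
\item $\F_n$ is the right-handed full twist, and $\widehat B$ is the closure of a braid $B$. For $n=2p$ we put $\bF_n:=\h^{-2p^2}\q^{-2p(p+1)}\KC(\F_n)$.
\item $P_n$ is the complex of the infinite twist \cite[Theorem 2.2]{Wil}. It lies in degrees $h\leq0$, and its terms have through-degree zero. In degrees $h>-2k$ it agrees with a complex homotopy equivalent to $\bF_n^k$.
\item A \emph{template} $T$ is a link diagram with $r$ empty boxes, where the $i$th box has an even number $n_i$ of strands at its top and at its bottom. Inserting complexes $X_i$ in the boxes gives a complex of vector spaces $[T;X_1,\dots,X_r]$. We abbreviate the cases $X_i=\bF_{n_i}^k$ and $X_i=P_{n_i}$ by $[T;\bF^k]$ and $[T;P]$.
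\item $T(k)$ is the link diagram obtained by filling each box with $\F_{n_i}^k$.
\end{itemize}
\end{definition}

An even link $L\subset M^r$ is described by a template $T$ with one box for each handle. By definition, $Kh(L)$ is the homology of $[T;P]$ with an overall shift.

We will often slide turnbacks through a twist. Let $Z=Z'Z''$ be a planar $(n,n)$-diagram without circles, factored through its $n-2m$ through-strands. Then $\F_nZ$ is isotopic to $Z'\F_{n-2m}Z''$, and this isotopy shifts $\KC$ by $\h^{2m(n-m)}\q^{2m(n+1-m)}$ \cite[Lemma 2.24]{Wil}. For even $n$ this says
\begin{equation}\label{eq:slide}
\bF_n\cdot Z\simeq Z'\cdot\bF_{n-2m}\cdot Z''.
\end{equation}

\subsection{The instanton cube}
For a link diagram $D$, let $C(D)$ be the dual vector space of $\KC(D)$. A dual generator is given the same bidegree as the original one, so the dual Khovanov differential has bidegree $(-1,0)$. We write $Kh_{h,q}(D)$ for its homology. A circle contributes $V=\kk[x]/(x^2)$, with $1$ in degree $q=-1$ and $x$ in degree $q=1$.

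A linear map has \emph{order} $(a,b)$ if it raises $h$ by at most $a$, raises $q$ by at most $b$, and raises $q-h$ by $b-a$ modulo $4$. Its \emph{leading term} is its component of bidegree $(a,b)$. A map between cubes is \emph{triangular} if it increases no coordinate of the vertex. We use the following facts.

\begin{enumerate}
\item[(I1)] \cite{KMunknot} $\Is$ is a functor on links in $\mathbb{R}^3$ and cobordisms, which need not be orientable. There is a K\"unneth isomorphism for split links, natural for split cobordisms. On planar unlinks and planar cobordisms, $\Is$ is the TQFT of $V$. If $K_0,K_1$ are the resolutions of a crossing of $K$, then band cobordisms give an exact triangle
\[\Is(K_1)\to\Is(K_0)\to\Is(K)\to\Is(K_1).\]

\item[(I2)] \cite[Theorems 1.1 and 1.2]{KMfilt} $C(D)$ has a triangular differential $\partial$ of order $(-1,0)$ with homology $\Is(D)$. Its leading term is the dual Khovanov differential. Each face of the cube is such a complex for the partially resolved diagram. Different auxiliary data give complexes related by triangular isomorphisms whose leading term is the identity. An isotopy of links gives a homotopy equivalence, with maps of order $(0,0)$ and homotopies of order $(1,0)$, after the same shift as for $\KC$.

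\item[(I3)] \cite[Proposition 1.5 and its proof]{KMfilt}; see also \cite{BHL,ISST}. These equivalences represent the isotopy maps on $\Is$. A planar saddle is represented by an edge of a larger cube. This is a triangular chain map of order $(0,1)$ whose leading term is the Khovanov saddle map.

\item[(I4)] Let $KHI(K)$ be the sutured instanton homology, over $\mathbb{C}$, of the exterior of an $m$-component link $K$ with meridional sutures. Then
\[\dim KHI(K)\leq2^{m-1}\dim I^\natural(K;\mathbb{C})\leq 2^{m-2}\dim\Is(K).\]
The first inequality is from \cite{Xie}. The second follows from $\dim\Is(K)=2\dim I^\natural(K;\kk)$ \cite[Lemma 7.7]{KMtait}. For a knot, $\dim KHI(K)$ is at least the number of non-zero coefficients of the Alexander polynomial \cite{KMalex}.
\end{enumerate}

Cancelling the leading term of $\partial$ gives an equivalent complex with underlying space $Kh_{*,*}(D)$, whose differential has order $(-1,0)$ and zero leading term. We call it the \emph{minimal model}.

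\begin{lemma}\label{lem:kunneth}
The K\"unneth isomorphism is represented by a triangular chain map
\[\kappa:C(D_1)\otimes C(D_2)\to C(D_1\sqcup D_2)\]
of order $(0,0)$ whose leading term is the identity.
\end{lemma}
\begin{proof}
This is the excision map on cubes from \cite{BHL,ISST}. Its components run from a vertex $v$ to vertices $u\leq v$. They count isolated instantons on the excision cobordism, with the cube surface $S_{vu}$ inserted, over a family of metrics of dimension $|v|-|u|=-\chi(S_{vu})$. It preserves the $\Z/4$ grading.

We read off its order as in \cite[Section 2]{KMfilt}. Put $Q=h-q$. By the dimension formula there, an isolated instanton of action $E$ from a generator $z$ to a generator $z'$ satisfies
\[Q(z')-Q(z)=8E+\chi(S_{vu})+|v|-|u|=8E.\]
For small perturbations $E\geq0$, so $q(z')\leq q(z)-(|v|-|u|)$. The leading term thus comes from flat connections with $u=v$. As explained in that section, these give the standard identification.
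\end{proof}

\subsection{Multiplication by closed braids}\label{sec:products}
Suppose that $D$ has a marked place with $n$ parallel strands, and let $B$ be an $n$-braid. Then $n$ planar saddles convert $\widehat B\sqcup D$ into the diagram $BD$ in which $B$ is inserted at that place. With the K\"unneth isomorphism this gives a product
\[\Is(\widehat B)\otimes\Is(D)\to\Is(BD),\qquad c\otimes z\mapsto c\cdot z.\]
For $n=1$ and trivial $B$, this makes $\Is(D)$ a $V$-module. We write $X$ for the action of $x$ on the first strand of the marked place, so $X^2=0$. By (I3) and Lemma \ref{lem:kunneth}, $X$ has order $(0,2)$ and its leading term is the usual basepoint action. Khovanov homology over $\kk$ is free over $V$ for this action \cite{Shu}.

For a positive braid word $B$, let $\psi(B)\in\Is(\widehat B)$ be the class of the Bennequin surface, which consists of $n$ disks and one band for each crossing. Each band is a Reidemeister 1 move followed by a saddle. By (I3), $\psi(B)$ is therefore represented by the \emph{bottom generator} $1^{\otimes n}$ at the zero vertex. This is the only generator with $h\leq0$ and $q\leq-n$, and it is non-zero in $Kh_{0,-n}(\widehat B)$.

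The following rules are consequences of (I1), since the cobordisms being compared are isotopic.
\begin{itemize}
\item Multiplication by $c$ commutes with any cobordism that is a product near the marked place.
\item We have $(Xc)\cdot z=c\cdot(Xz)$.
\item The map $c\mapsto c\cdot\psi(B')$ is induced by the bands that add the crossings of $B'$. In particular $\psi(B)\cdot\psi(B')=\psi(BB')$.
\end{itemize}

\subsection{Large surgeries}\label{sec:surgery}
Let $Y$ be a closed $3$-manifold and $\omega$ a closed $1$-cycle modulo $2$. In this subsection $\II(Y;\omega)$ denotes either of two groups.
\begin{itemize}
\item The group $\Is(Y,K)$ over $\kk$, for a fixed link $K$, with bundle twisted along $\omega$.
\item The group $I(Y|R)_{w+\omega}$ over $\mathbb{C}$ of \cite[Section 7]{KMsutures}. Here $R$ is a fixed connected surface of genus $g\geq2$, disjoint from $\omega$, and $w\cdot R$ is odd. This group is the generalized eigenspace of $(\mu(R),\mu(\mathrm{pt}))$ for the eigenvalues $(2g-2,2)$.
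\end{itemize}
Surgery curves are disjoint from $K$, $R$, $w$ and $\omega$. If $c$ is a framed knot with meridian $c^*$, Floer's exact triangle \cite[Theorem 2.1]{Sca} gives
\begin{equation}\label{eq:tri1}
|\dim\II(Y_{\pm1}(c);\omega)-\dim\II(Y;\omega)|\leq\dim\II(Y_0(c);\omega+c^*).
\end{equation}
Scaduto states the theorem for $K=\emptyset$. His proof, adapted from \cite[Section 7]{KMunknot}, uses cobordisms that are products away from $c$, and it is unaffected by a singular locus in that product region. The maps commute with $\mu(R)$ and $\mu(\mathrm{pt})$, so the triangle restricts to eigenspaces. Applying \eqref{eq:tri1} to the dual knot in $Y_k(c)$ gives
\begin{equation}\label{eq:tri2}
|\dim\II(Y_{k+1}(c);\omega)-\dim\II(Y_k(c);\omega)|\leq\dim\II(Y;\omega+c).
\end{equation}

Let $J$ be a framed link with $r\geq1$ components, and let $Y_k(J)$ be the surgery with every framing increased by $k\in\Z$. Put $f_{Y,J}(k):=\dim\II(Y_k(J);0)$. We write $f\sim f'$ if $f-f'=O(|k|^{r-1})$.

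\begin{lemma}\label{lem:surgery}
Up to $\sim$, the function $f_{Y,J}$ is independent of the framing of $J$. If $c\subset Y\setminus J$ is a framed knot with $\II(Y_0(c);c^*+J)=0$, then $f_{Y,J}\sim f_{Y_{\pm1}(c),J}$.
\end{lemma}
\begin{proof}
Write $J=J_1\cup J'$. Applying \eqref{eq:tri2} $|k|$ times gives
\[\dim\II(Y_k(J);\omega)\leq|k|\dim\II(Y_k(J');\omega+J_1)+\dim\II\big((Y_0(J_1))_k(J');\omega\big).\]
By induction on $r$,
\[\dim\II(Y_k(J);\omega)\leq|k|^r\dim\II(Y;\omega+J)+O(|k|^{r-1}).\]
Changing the framing of $J_1$ by one changes $f_{Y,J}$ by at most $\dim\II(Y_k(J');J_1)=O(|k|^{r-1})$. For the second claim, \eqref{eq:tri1} bounds the difference by $\dim\II((Y_0(c))_k(J);c^*)$. The coefficient of $|k|^r$ in our estimate for this dimension is zero by hypothesis.
\end{proof}

\section{A vanishing theorem on four strands}\label{sec:vanishing}
The goal of this section is to prove Theorem \ref{thm:vanishing}. For a positive $3$-braid $A$, consider the links
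\[\Lambda(A):=\widehat{A\F_4},\qquad \Lambda'(A):=\widehat{A\F_4\sigma_3},\qquad \Lambda''(A):=\widehat{A\sigma_1^2}.\]
The first two are closed $4$-braids and the third is a closed $3$-braid. The marked place is on the three strands at the start of $A$.

The $0$-resolution of the last crossing of $\Lambda'(A)$ is $\Lambda(A)$. Its $1$-resolution becomes $\Lambda''(A)$ after sliding the turnback through $\F_4$, and this isotopy is supported away from $A$. We obtain an exact triangle
\begin{equation}\label{eq:skein}
\Is(\Lambda''(A))\xrightarrow{\ g_A\ }\Is(\Lambda(A))\longrightarrow\Is(\Lambda'(A))\longrightarrow\Is(\Lambda''(A)).
\end{equation}
Put $y_A:=g_A(\psi(A\sigma_1^2))$. We will show that $y_A$ is non-zero although, for a suitable $A$, its counterpart in Khovanov homology vanishes. This leaves very little choice for $y_A$.

\subsection{A non-zero class}
\begin{lemma}\label{lem:nonzero}
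For every positive $3$-braid $A$ we have $Xy_A\neq0$.
\end{lemma}
\begin{proof}
Let $B_k=\F_3^k\sigma_1\sigma_2$, whose closure is $T(3,3k+1)$, and put $a_k=\dim\Is(\widehat{B_k})$.

\emph{Step 1: $X$ has rank at least $4k+1$ on $\Is(\widehat{B_k})$.}
The Khovanov homology of $T(3,3k+1)$ over $\kk$ has dimension $8k+2$ \cite{Gil}. Its Alexander polynomial has $4k+1$ non-zero coefficients, so $a_k\geq8k+2$ by (I4). The minimal model therefore has zero differential. The leading term of $X$ has rank $4k+1$, and the rank of $X$ is at least as large.

\emph{Step 2: for a fixed positive $3$-braid $A'$, the map $c\mapsto c\cdot\psi(A')$ on $\Is(\widehat{B_k})$ has kernel and cokernel of dimension $O(1)$.}
This map adds the crossings of $A'$ one at a time. The third link in each skein triangle is the closure of $\F_3^k$ times a fixed tangle with a turnback. The turnback absorbs $\F_3^k$, so this link is independent of $k$.

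\emph{Step 3: $\dim\ker g_{B_kA}=O(1)$.}
Let $K_k$ be the closure of the $3$-braid $B_kA\F_3$. By Step 2, both $\Is(K_k)$ and $\Is(\Lambda''(B_kA))$ have dimension $a_k+O(1)$.

Since $\F_4=\F_3\,\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3$, the link $\Lambda(B_kA)$ is the union of $K_k$ with its braid axis, and $\Lambda'(B_kA)$ is a band sum of $K_k$ with that axis. Let $U$ be a parallel copy of the axis, encircling the marked place. Each family is obtained from its member with $k=0$ by twisting $k$ times along $U$. Equivalently, it is obtained by large surgery on the dual knot $J$ in $Y=S^3_0(U)$. In $Y$, the link $\Lambda(B_0A)$ is isotopic to the split union of $K_0$ and an unknot. The link $\Lambda'(B_0A)$ is a handle slide of $K_0$, so it is isotopic to $K_0$.

During these isotopies the link crosses $J$ finitely many times. Each crossing is effected by $\pm1$-surgery on a small circle $c$ around one strand of the link and one strand of $J$. The manifold $Y_0(c)$ contains a sphere meeting the link once, so it carries no singular flat connections for any bundle. Lemma \ref{lem:surgery} with $r=1$ now gives
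\[\dim\Is(\Lambda(B_kA))=2a_k+O(1),\qquad\dim\Is(\Lambda'(B_kA))=a_k+O(1).\]
By exactness of \eqref{eq:skein},
\[2\dim\ker g_{B_kA}=\dim\Is(\Lambda''(B_kA))-\dim\Is(\Lambda(B_kA))+\dim\Is(\Lambda'(B_kA))=O(1).\]

\emph{Step 4.}
Suppose that $Xy_A=0$. The rules of Section \ref{sec:products} give, for every $c\in\Is(\widehat{B_k})$,
\[g_{B_kA}\big((Xc)\cdot\psi(A\sigma_1^2)\big)=(Xc)\cdot y_A=c\cdot(Xy_A)=0.\]
By Steps 1 and 2, $\dim\ker g_{B_kA}\geq4k-O(1)$. This contradicts Step 3.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vanishing}}
We need two known computations, stated in the standard normalization. First, the non-zero groups $Kh^{h,q}(T(4,5);\Z)$ with $q\leq21$ are \cite{Atlas}
\begin{equation}\label{eq:table}
\begin{aligned}
\Z:&\quad(0,11),\ (0,13),\ (2,15),\ (3,19),\ (4,17),\ (4,19),\ (5,21),\ (6,19),\ (6,21),\\
\Z/2:&\quad(3,17),\ (7,21).
\end{aligned}
\end{equation}
Second, $Kh^{7,18}(T(4,4);\Z)=Kh^{8,18}(T(4,4);\Z)=0$ \cite[Theorem 2.1]{Ren}. The torsion in bidegree $(7,21)$ is the reason for working in characteristic two.

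\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
For closures of positive $4$-braids, we shift $q$ so that the bottom generator has bidegree $(0,0)$. This adds $4$ to the grading of $\KC$. It subtracts $11$ from the standard grading for $T(4,5)$, and $8$ for $T(4,4)$.

The complex $C(\Lambda''(A))$ lies in $h\geq0$, $q\geq-3$. The $1$-resolution contributes $\h\q$ and sliding the turnback contributes $\h^6\q^8$. Hence the Khovanov homology of the quotient $C(\Lambda'(A))/C(\Lambda(A))$ lies in $h\geq7$, $q\geq10$. In bidegree $(7,10)$ it is spanned by the bottom generator of $\Lambda''(A)$.

Let $A_1=1$, $A_2=\sigma_2$ and $A_3=\sigma_1\sigma_2$. Then $\Lambda(A_1)=T(4,4)$ and $\Lambda'(A_3)=T(4,5)$. For $j=1,2$, the links $\Lambda'(A_j)$ and $\Lambda(A_{j+1})$ are closures of conjugate braids. The skein exact sequences show that all of these links have the same Khovanov homology in the range where $h\leq5$ or $q\leq8$. By \eqref{eq:table}, the part of this range with $q\leq10$ has one generator in each of the bidegrees
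\begin{equation}\label{eq:low}
(0,0),\ (0,2),\ (2,4),\ (2,6),\ (3,6),\ (3,8),\ (4,6),\ (4,8),\ (5,10),\ (6,8).
\end{equation}
Moreover $Kh_{7,10}(T(4,4))=0$ and $Kh_{7,10}(T(4,5))\neq0$. We may therefore choose $A\in\{A_1,A_2,A_3\}$ with
\[Kh_{7,10}(\Lambda(A))=0,\qquad Kh_{7,10}(\Lambda'(A))\neq0.\]
For this $A$, the bottom generator of $\Lambda''(A)$ is in the image of $Kh_{7,10}(\Lambda'(A))$. It is therefore killed by the connecting map to $Kh_{6,10}(\Lambda(A))$, which is the leading term of $g_A$.

Now work in the minimal model of $\Lambda(A)$. By (I3), $y_A$ is represented by a sum of generators with $h\leq6$, $q\leq10$ and $q\equiv h\pmod4$. We have just seen that it has no term in bidegree $(6,10)$. By \eqref{eq:low}, it lies in the span $W$ of the generators in bidegrees $(0,0)$, $(2,6)$ and $(4,8)$.

Let $z_1$ and $z_2$ be the generators in bidegrees $(2,4)$ and $(4,6)$. The differential lowers $h$ by an odd number, does not raise $q$, and has zero leading term. So \eqref{eq:low} shows that $z_1$ and $z_2$ are cycles. Khovanov homology is free over $V$ and vanishes in bidegrees $(2,2)$ and $(4,4)$. Hence the leading terms of $Xz_1$ and $Xz_2$ are the generators in bidegrees $(2,6)$ and $(4,8)$. Both elements lie in $W$, so together with the bottom generator they span $W$. We conclude that
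\[y_A=\epsilon\,\psi(A\F_4)+Xz\]
for some $\epsilon\in\kk$ and $z\in\Is(\Lambda(A))$. Since $X^2=0$, Lemma \ref{lem:nonzero} forces $\epsilon=1$.

Put $\beta_0=A\F_4\sigma_3$. The second map of \eqref{eq:skein} kills $y_A$, commutes with $X$, and sends $\psi(A\F_4)$ to $\psi(\beta_0)$. Thus $\psi(\beta_0)=Xz'$ for some $z'$, and
\[\psi(\beta_0^2)=(Xz')\cdot(Xz')=z'\cdot(X^2z')=0.\]
The word $\beta$ is obtained from $\beta_0^2$ by adding positive crossings, so $\psi(\beta)=0$.
\end{proof}

\begin{remark}
Kronheimer and Mrowka found a non-zero differential in the rational spectral sequence of $T(4,5)$ \cite{KMfilt}. That differential does not involve the bottom generator.
\end{remark}

\section{Bounding instanton homology by the infinite twist}\label{sec:upper}
The goal of this section is the following estimate. Superscripts on $H$ indicate the range of bidegrees that is counted.

\begin{theorem}\label{thm:upper}
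Let $T$ be a template with $r\geq1$ boxes. For all sufficiently large $e$,
\[\dim\Is(T(k))\leq\dim H^{h\geq-2rk,\ \delta\leq e}[T;P]+O(k^{r-1})\qquad\text{as }k\to\infty.\]
\end{theorem}

\subsection{Nearly thin complexes}
We record the two filtrations by a Rees construction. Give the variables of $\kk[s,t]$ the bidegrees $(1,0)$ and $(0,1)$. Given a map of order $(a,b)$, multiply its matrix entry from $z$ to $z'$ by
\[s^{h(z)+a-h(z')}\,t^{q(z)+b-q(z')}.\]
The result is homogeneous of bidegree $(a,b)$. In this way $C(D)$ becomes a finitely generated free bigraded complex $\bC(D)$ over $\kk[s,t]$. Setting $s=t=0$ recovers the dual Khovanov complex, and setting $s=t=1$ recovers $(C(D),\partial)$. We work in the homotopy category of such complexes, which is triangulated.

\begin{definition}
A sequence of complexes $(Q_k)$ is \emph{thin} if there is an $e$ such that the homology of every $Q_k/(s,t)$ lies in $\delta\leq e$. A sequence $(C_k)$ is \emph{nearly thin} if there are an $e$ and a thin sequence $(Q_k)$ such that $(st)^e\,\id_{C_k}$ is homotopic to a composite $C_k\to Q_k\to C_k$ whose first map has bidegree $(0,0)$.
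\end{definition}

Both properties are preserved by shifts that do not depend on $k$, and $e$ may always be increased.

\begin{lemma}\label{lem:thin}
\begin{enumerate}[(i)]
\item If $A_k\to B_k\to C_k$ are exact triangles and $(A_k)$ and $(C_k)$ are nearly thin, then so is $(B_k)$.
\item Let $\gamma_k:C_k\to C_k'$ be maps whose cones are nearly thin. If $(st)^a\gamma_k\simeq0$ for a fixed $a$, then $(C_k)$ is nearly thin.
\item If $(C_k)$ is nearly thin, then there is an $e$ such that, for all $k$,
\[\dim H(C_k|_{s=t=1})\leq\dim H^{\delta\leq e}(C_k/(s,t)).\]
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the index $k$ and suppress fixed shifts.

For (i), let $(st)^e$ factor through $f:C\to Q$ and through $f':A\to Q'$. Let $\iota:K\to B$ be the fiber of $B\to C\to Q$. Then $(st)^e\iota$ becomes zero in $C$, so it lifts to a map $K\to A$. Let $\iota':K'\to K$ be the fiber of $K\to A\to Q'$. Then $(st)^{2e}\iota\iota'=0$, so $(st)^{2e}\id_B$ factors through the cone of $\iota\iota'$. By the octahedral axiom this cone is an extension of $Q$ and $Q'$, so it is thin.

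For (ii), the hypothesis says that $(st)^a\id_C$ factors through the fiber of $\gamma$, which is nearly thin.

For (iii), replace $C$ and $Q$ by minimal models. We have
\[(st)^e\id+gf=\partial G+G\partial\]
for some homotopy $G$, where $f:C\to Q$ has bidegree $(0,0)$ and all generators of $Q$ have $\delta\leq e$. An entry $s^it^j$ of $f$ from $z$ to $z'$ satisfies $\delta(z)-\delta(z')=j-2i\leq j$. Let $\Omega$ be the set of generators of $C$ with $\delta>2e$. On $\Omega$, every entry of $f$ is divisible by $t^{e+1}$.

The $\Omega\times\Omega$ block of $\partial G+G\partial$ therefore has the form $t^e(s^e\id+tM)$, and its determinant is non-zero. Hence $2\rank\partial\geq|\Omega|$ over $\kk(s,t)$. By homogeneity, $\partial$ has the same rank at $s=t=1$. If $C$ has $N$ generators, then its homology at $s=t=1$ has dimension $N-2\rank\partial\leq N-|\Omega|$. This is the claim, with $2e$ in place of $e$.
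\end{proof}

\subsection{Reducing to twists on two strands}
We first upgrade Theorem \ref{thm:vanishing} to a local statement with a uniform bound.

\begin{lemma}\label{lem:local}
There is an integer $a$ with the following property. Let $\beta D$ be obtained from any diagram $D$ by inserting $\beta$ in four parallel strands. Let $\gamma:\bC(D)\to\bC(\beta D)$ be the inclusion of the face on which all crossings of $\beta$ are $0$-resolved. Then $(st)^a\gamma\simeq0$.
\end{lemma}
\begin{proof}
Let $b$ be the bottom generator of $C(\widehat\beta)$. It is a boundary by Theorem \ref{thm:vanishing}. Hence $(st)^ab=\partial\xi$ in $\bC(\widehat\beta)$, where $a$ depends only on the range of bidegrees in $C(\widehat\beta)$.

Let $\nu:\bC(\widehat\beta\sqcup D)\to\bC(\beta D)$ be the composite of the four saddles, and consider the chain map $z\mapsto\nu\kappa(b\otimes z)$. Since $\nu$ and $\kappa$ are triangular, its image lies in the face $\bC(D)$. So it equals $\gamma\theta$ for a chain map $\theta$ of bidegree $(0,0)$. Modulo $(s,t)$, the map $\theta$ merges four circles labelled $1$ into $D$, which is the identity. Thus $\theta$ is an isomorphism. Finally, $z\mapsto\nu\kappa(\xi\otimes z)$ is a null-homotopy of $(st)^a\gamma\theta$.
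\end{proof}

\begin{proposition}\label{prop:strip}
For every template $T$ there is an $e$ such that, for all $k\geq0$,
\[\dim\Is(T(k))\leq\dim H^{\delta\leq e}[T;\bF^k].\]
\end{proposition}
\begin{proof}
Let $\bC(T,k)$ be the shift of $\bC(T(k))$ whose reduction is dual to $[T;\bF^k]$. By Lemma \ref{lem:thin}(iii), it suffices to show that this sequence is nearly thin. We induct on $\sum n_i$.

The complex $\bF_2^k$ is equivalent to one whose terms are the turnback diagrams with shifts $\h^{-i}\q^{-1-2i}$ for $0\leq i<2k$, together with the identity diagram with shift $\h^{-2k}\q^{-4k}$. All of these have $\delta\in\{-1,0\}$. If every $n_i\leq2$, the sequence is therefore thin.

Suppose instead that $n_1\geq4$. Insert $\beta$ in four strands next to the first box. The cone of the resulting map $\gamma$ is filtered by the faces indexed by the non-zero resolutions of $\beta$. The number of these faces is independent of $k$. Each such resolution has a turnback facing the box, which we slide through the $k$ twists. This is an isotopy to $T'(k)$, where $T'$ is a template independent of $k$ with $n_1-2$ strands in its first box. By (I2) and \eqref{eq:slide}, the face is equivalent to a fixed shift of $\bC(T',k)$.

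The cone of $\gamma$ is thus nearly thin, by induction and Lemma \ref{lem:thin}(i). Lemmas \ref{lem:local} and \ref{lem:thin}(ii) complete the induction.
\end{proof}

\subsection{Finite and infinite twists on finitely many diagonals}
Delooping and Gaussian elimination \cite{BN2} reduce a complex of planar diagrams over $\kk$ to a \emph{minimal} complex, which is unique up to isomorphism. Its terms are shifted diagrams $\h^a\q^bZ$ without circles, and we set $\delta=b-2a$ for such a term. Let $E_n(k)$ be the minimal complex of $\bF_n^k$, and from now on take $P_n$ to be minimal. By Definition \ref{def:notation}, we may assume that $E_n(k)$ and $P_n$ agree in degrees $h\geq-2k+2$.

\begin{lemma}\label{lem:count}
Fix an even $n$. The $\delta$-degrees of the terms of $E_n(k)$ are bounded below, uniformly in $k$. For each $e$ there is an $N$, independent of $k$, such that:
\begin{enumerate}[(i)]
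\item each homological degree of $E_n(k)$ contains at most $N$ terms with $\delta\leq e$;
\item there are no such terms in degrees $h<-2k-N$.
\end{enumerate}
Consequently the lower bound and (i) also hold for $P_n$.
\end{lemma}
\begin{proof}
We induct on $n=2p$. The case $n=0$ is trivial, and the case $n=2$ follows from the description of $\bF_2^k$ above.

Let $p\geq2$ and $\lambda=\h^{-2p^2}\q^{-2p(p+1)}$. The terms of $\bF_n$ are $\lambda\cdot\id$ and, after delooping, finitely many shifted diagrams $Z$ of through-degree less than $n$. Expanding one twist at a time exhibits $\bF_n^k$ as an iterated cone of
\[\lambda^k\cdot\id\qquad\text{and}\qquad\lambda^j\,\bF_n^{k-1-j}\cdot Z\quad(0\leq j<k).\]
By \eqref{eq:slide}, each piece of the second kind is equivalent to $\lambda^jZ'E_{n'}(k-1-j)Z''$ for some $n'<n$.

The shift $\lambda$ raises $\delta$ by $2p(p-1)>0$. The lower bound follows by induction. It also follows that only boundedly many $j$ contribute terms with $\delta\leq e$. Each of these pieces satisfies (i) and (ii) by induction, and passing to the minimal complex only removes terms.
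\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Take $e$ at least as large as in Proposition \ref{prop:strip}, and replace $[T;\bF^k]$ by $[T;E(k)]$.

A choice of one term in each box contributes a bounded number of generators. Their $\delta$-degrees differ by a bounded amount from the sum of the $\delta$-degrees of the terms. Since $\delta$ is bounded below in each box, a generator with $\delta\leq e+2$ uses only terms with $\delta\leq e'$, for some fixed $e'$. Call these terms \emph{low}. By Lemma \ref{lem:count}, $E_n(k)$ has $O(k)$ low terms, and only $O(1)$ of them lie in degrees below $-2k+2$.

Let $B$ be spanned by the generators for which every box has degree at least $-2k+2$. It is a subcomplex of both $[T;E(k)]$ and $[T;P]$, and it lies in degrees $h\geq-2rk$. The quotient $[T;E(k)]/B$ has $O(k^{r-1})$ generators with $\delta\leq e$. Therefore
\[\dim H^{\delta\leq e}[T;E(k)]\leq\dim H^{\delta\leq e}(B)+O(k^{r-1}).\]

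The differential of $[T;P]$ raises the degree in at most one box, and only by one. So a generator outside $B$ can have a component of its differential in $B$ only if one box has degree exactly $-2k+1$ and all others have degree at least $-2k+2$. There are $O(k^{r-1})$ such generators with $\delta\leq e+2$. This bounds the rank of the connecting map from $H([T;P]/B)$ to $H^{\delta\leq e}(B)$. The long exact sequence gives
\[\dim H^{\delta\leq e}(B)\leq\dim H^{h\geq-2rk,\ \delta\leq e}[T;P]+O(k^{r-1}).\]
Combining the two estimates with Proposition \ref{prop:strip} proves the theorem.
\end{proof}

The same count of low terms gives, for every $e$,
\begin{equation}\label{eq:easy}
\dim H^{h\geq-d,\ \delta\leq e}[T;P]=O(d^r).
\end{equation}

\section{The growth of instanton homology under twisting}\label{sec:lower}
In this section we use sutured instanton homology $SHI$, with complex coefficients. Our goal is the following theorem.

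\begin{theorem}\label{thm:growth}
Let $(N,\gamma)$ be a connected, taut, balanced sutured manifold, and let $J\subset N$ be any framed link with $r\geq1$ components. Then
\[\dim SHI(N_k(J),\gamma)\geq|k|^r-O(|k|^{r-1}).\]
\end{theorem}

We quote four facts.
\begin{enumerate}
\item[(S1)] \cite[Section 7]{KMsutures} A \emph{closure} $Y$ of $N$ is formed by attaching $\Sigma\times[-1,1]$ along the sutures, with $\Sigma$ connected, and gluing the two resulting boundary components together. Their common image $R$ may be taken to have genus $g\geq2$. Then $SHI(N,\gamma)=I(Y|R)_w$ is independent of the closure. In particular it is unchanged by attaching a \emph{product handle}, that is, a thickened band with its feet on the sutures.
\item[(S2)] \cite[Proposition 7.5]{KMsutures} If $R$ is homologous to a connected surface of smaller positive genus, then $I(Y|R)_{w'}=0$ for every $w'$ with $w'\cdot R$ odd.
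\item[(S3)] \cite[Proposition 7.11]{KMsutures} Call a decomposing surface $S$ \emph{good} if it is connected, has non-empty boundary, and each boundary component crosses the sutures. If $N'$ is obtained from $N$ by decomposing along a good surface, and both are balanced, then $SHI(N')$ is a summand of $SHI(N)$.
\item[(S4)] \cite[Theorem 4.2]{Gab}, \cite[Lemma 4.5 and Section 8]{Juh} A taut balanced sutured manifold can be reduced to a product by a finite sequence of decompositions along good surfaces, through balanced sutured manifolds.
\end{enumerate}

Write $f_J(k)=\dim SHI(N_k(J),\gamma)$. A closure of $N$ gives closures of all surgeries inside $N$, so Lemma \ref{lem:surgery} applies to $f_J$. The next lemma will let us move $J$ off each surface of the hierarchy.

\begin{lemma}\label{lem:moves}
Let $(N,\gamma)$ be connected and balanced. Let $\Gamma\subset\pi_1(N)$ be the normal subgroup generated by the simple closed curves in $R_+(\gamma)$ that are non-zero in $H_1(R_+(\gamma))$. If corresponding components of $J$ and $J'$ are conjugate in $\pi_1(N)/\Gamma$, then $f_J\sim f_{J'}$.
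\end{lemma}
\begin{proof}
Framings are irrelevant by Lemma \ref{lem:surgery}, so there are two moves to check.

The first is a crossing change between two strands of $J$. It is effected by $\pm1$-surgery on a small circle $c$ around them. The disk bounded by $c$ caps off to a sphere in $Y_0(c)$ that misses $w$, meets $c^*$ once, and meets $J$ twice. The bundle determined by $w+c^*+J$ is non-trivial on this sphere, so it has no flat connections. Lemma \ref{lem:surgery} applies. Hence $f_J$ depends, up to $\sim$, only on the free homotopy classes of the components.

The second move multiplies a component $J_i$ by a conjugate of $\ell^{\pm1}$, where $\ell$ is one of the curves defining $\Gamma$. Push $\ell$ into $N$ to obtain a curve $c$ with the surface framing, and let $A$ be the thin annulus between $c$ and $\ell$. Push a finger of $J_i$ along an arbitrary path and across $c$, so that $J$ meets $A$ exactly once. Twisting along $A$ identifies $N_{\pm1}(c)$ with $N$ as a sutured manifold, and it changes $J_i$ by the required move.

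It remains to check the hypothesis of Lemma \ref{lem:surgery} for this $c$. The curve $\ell$ is non-separating in $R$. Otherwise the side missing the connected surface $\Sigma$ would be a null-homology of $\ell$ in $R_+(\gamma)$. In $Y_0(c)$ we can compress $R$ along $\ell$ to a connected surface of genus $g-1$. By (S2), $\II(Y_0(c);c^*+J)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Choose a hierarchy $N=N_0\rightsquigarrow N_1\rightsquigarrow\cdots\rightsquigarrow N_m$ as in (S4). We show by downward induction on $i$ that the inequality holds for every link in every connected sutured manifold $W$ obtained from $N_i$ by attaching product handles.

For $i=m$, the manifold $W$ is a product, so $\Gamma=\pi_1(W)$. By Lemma \ref{lem:moves} we may take $J$ to be a zero-framed unlink in a ball. Then $W_k(J)$ is obtained by attaching product handles to a punctured connected sum of $r$ lens spaces with one suture. Its sutured homology is the framed instanton homology of that connected sum. This has Euler characteristic of absolute value $|k|^r$ \cite{Sca}.

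Now let $i<m$, and let $S$ be the surface that decomposes $N_i$. Slide the feet of the handles of $W$ away from $\partial S$. Choose a point at which $\partial S$ crosses a suture, and attach one more product handle with a foot on each side of that point. Call the result $W^+$. Decomposing $W^+$ along $S$ gives a sutured manifold $W'$ obtained from $N_{i+1}$ by attaching product handles. It is connected, because the new handle joins the two sides of $S$.

Close up the core of the new band in $R_+$ by a short arc across $\partial S$. The resulting curve $\ell$ meets $S$ exactly once, so it is non-zero in $H_1(R_+)$. By van Kampen's theorem, $\pi_1(W^+)$ is generated by $\pi_1(W')$ and $\ell$. Lemma \ref{lem:moves} therefore gives a link $J'\subset W'$ with $f_{J'}\sim f_J$ in $W^+$. Since $S$ misses $J'$, it is still a good decomposing surface after surgery on $J'$. By (S1) and (S3),
\begin{align*}
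\dim SHI(W_k(J))=\dim SHI(W^+_k(J))&=\dim SHI(W^+_k(J'))+O(|k|^{r-1})\\
&\geq\dim SHI(W'_k(J'))-O(|k|^{r-1}).
\end{align*}
The inductive hypothesis applies to $W'$.
\end{proof}

\begin{corollary}\label{cor:lower}
Let $L\subset M^r$ be an even link with irreducible exterior and template $T$, where $r\geq1$. There is a $c>0$ such that $\dim\Is(T(k);\kk)\geq ck^r$ for all large $k$.
\end{corollary}
\begin{proof}
Let $N$ be the exterior of $L$, with two meridional sutures on each boundary torus. Since $L$ is even, no sphere meets it exactly once. The annuli $R_\pm$ are therefore incompressible, and $N$ is taut. View $M^r$ as zero-surgery on an unlink encircling the boxes, and let $J$ consist of the cores of the surgery tori. For a suitable framing and sign, $N_{\pm k}(J)$ is the sutured exterior of $T(k)\subset S^3$. Now apply Theorem \ref{thm:growth} and (I4).
\end{proof}

\section{Detection theorems in $M^r$}\label{sec:proof}
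\subsection{Invariance under diffeomorphisms}
Invariance under isotopy is proved in \cite{Wil}. We also need invariance under diffeomorphisms. Versions of this appear in \cite{MMSW} for null-homologous links and in \cite{RSWWZ} over $\mathbb{Q}$. We include the short argument in our setting.

\begin{lemma}\label{lem:diffeo}
If $\Phi$ is an orientation-preserving diffeomorphism of $M^r$, then $Kh(\Phi(L))\cong Kh(L)$ up to an overall shift.
\end{lemma}
\begin{proof}
View $M^r$ as zero-surgery on the unlink $U=U_1\cup\dots\cup U_r$ encircling the boxes. By \cite[Corollary 3.8]{Wil}, $Kh(L)$ is the limit of the Khovanov homologies of the links obtained by twisting $k_i$ times along each $U_i$. The shifts there simplify to $(\h\q^3)^{-\sum k_i\eta_i^2/2}$, where $\eta_i=\mathrm{lk}(L,U_i)$. So $Kh(L)$ depends only on the isotopy class of the pair $(L,U)$ in $S^3$.

By Laudenbach \cite{Lau}, the mapping class group is generated by permutations and reversals of handles, twists about belt spheres, and handle slides. The first two change $(L,U)$ by an isotopy. A sphere twist changes one $k_i$ by one, which only shifts the limit.

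For a slide, place the first two boxes side by side. The slide replaces $U_1$ by a curve encircling the strands of both boxes. Let $P'$ be any truncation of $P_{n_2}$ to finitely many top degrees. The braid $\F_{n_1+n_2}$ is the product of $\F_{n_1}$, $\F_{n_2}$, and $n_1$ wraps of a single strand around the second bundle. By \cite[Lemmas 2.26 and 3.12]{Wil}, $P'$ absorbs $\bF_{n_2}$, and it absorbs each wrap with shift $\h^{n_2}\q^{n_2}$. The total shift $(\h\q)^{n_1n_2}$ is the difference of the normalizations, so
\[\bF_{n_1+n_2}\cdot(\id\sqcup P')\simeq\bF_{n_1}\sqcup P'.\]
Iterating this equivalence and lengthening $P'$ identifies the two homologies in every degree.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement is unaffected by overall shifts. Suppose first that the exterior of $L$ is irreducible, so that $\rho(L)=r$. If $r=0$, then $Kh(L)$ is non-zero and finite-dimensional, as required. If $r\geq1$, Corollary \ref{cor:lower} and Theorem \ref{thm:upper} give
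\[ck^r\leq\dim\Is(T(k))\leq\dim H^{h\geq-2rk,\ \delta\leq e}[T;P]+O(k^{r-1})\]
for all large $e$. Taking $k=\lfloor d/2r\rfloor$ gives the lower bound. The upper bound is \eqref{eq:easy}.

In general, take the prime decomposition of the exterior of $L$ and fill the link back in. By uniqueness of the prime decomposition of $M^r$, we obtain
\[(M^r,L)\cong(M^{r_0},\emptyset)\#(M^{r_1},L_1)\#\cdots\#(M^{r_m},L_m),\]
where each $L_j$ is even and has irreducible exterior. Uniqueness of the prime decomposition of the exterior gives $\rho(L)=r_1+\dots+r_m$.

By Lemma \ref{lem:diffeo}, we may assume that the template of $L$ is a disjoint union of templates for the $L_j$, with no strands through the remaining $r_0$ handles. Hence $Kh(L)\cong\bigotimes_jKh(L_j)$. In each factor, $h$ is bounded above and $\delta$ is bounded below. Write $N(d,e)$ and $N_j(d,e)$ for the sums in the theorem. For a suitable constant $b$,
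\[\prod_jN_j(d/m,\,e/m)\ \leq\ N(d,e)\ \leq\ \prod_jN_j(d+b,\,e+b).\]
The theorem now follows from the irreducible case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Theorem \ref{thm:main} shows that $Kh(L)\neq0$, and that $Kh(L)$ is infinite-dimensional if $\rho(L)\geq1$. If $\rho(L)=0$, then $L$ is isotopic to a link that misses all of the handles. In that case $Kh(L)$ is its ordinary Khovanov homology as a link in $S^3$. There is no grading shift, because $L$ is null-homologous \cite[Theorem 1.1]{Wil}. This proves (i) and (iii).

If $\dim Kh(L)=2$, then $L$ lies in a ball and its reduced Khovanov homology over $\kk$ has dimension one. It is therefore the unknot by \cite{KMunknot}. The converse is immediate.
\end{proof}

\begin{remark}
The examples computed in \cite[Section 4]{Wil} illustrate Theorem \ref{thm:main}. Each is supported on two diagonals. The two links in $M^1$ have eventually periodic homology, so the sum in the theorem grows linearly in $d$. For the crossingless knot in $M^2$, the rank in degree $-d$ grows linearly, so the sum grows quadratically.
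\end{remark}

\end{document}
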